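\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\tB}{\widetilde B}
\newcommand{\hb}{\bar h}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{A Khintchine theorem for the horocycle flow on moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the shrinking target problem for small balls for the horocycle flow on strata of translation surfaces. Let $\M$ be an affine invariant submanifold of unit area surfaces, of real dimension $D$, which is not a closed orbit. For every $y\in\M$ and every non-increasing function $\epsilon$, almost every orbit comes within $\epsilon(t)$ of $y$ at arbitrarily large times $t$ if and only if $\int\epsilon^{D-1}$ diverges. The time needed to reach the ball of radius $r$ about $y$ is of order $r^{-(D-1)}$.
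\end{abstract}

\maketitle

\section{Introduction}

The action of $SL(2,\R)$ on a stratum of translation surfaces contains two basic flows, the Teichm\"uller geodesic flow and the horocycle flow. Each is ergodic for every ergodic $SL(2,\R)$-invariant probability measure, so a typical orbit passes arbitrarily close to every surface in the support of the measure. The \emph{shrinking target problem} asks how close it comes in a given time.

For geodesic flows on locally symmetric spaces, the subject goes back to Sullivan~\cite{Sullivan} and Kleinbock--Margulis~\cite{KM}, whose targets are neighborhoods of the cusp. Maucourant~\cite{Maucourant} treated balls in hyperbolic manifolds. In moduli space, cusp excursions of geodesics were studied by Masur~\cite{Masur}, and targets in the interior by Aimino--Nicol--Todd~\cite{ANT} and by Dowdall--Work, who proved the following:

\begin{Theorem}[\cite{DW}]
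Let $\mu$ be an ergodic $SL(2,\R)$-invariant probability measure on a stratum, let $g_t$ be the geodesic flow, and let $E_1\supset E_2\supset\cdots$ be measurable $SO(2)$-invariant sets. The set of $x$ with $g_nx\in E_n$ for infinitely many $n$ is null if $\sum\mu(E_n)<\infty$, and has full measure otherwise.
\end{Theorem}

Less is known for unipotent flows, which mix only polynomially. Athreya and Margulis~\cite{AM1,AM2} proved logarithm laws for their cusp excursions on homogeneous spaces, and proposed the study of general targets in~\cite[\S6]{AM1}. For cusp excursions on strata, see~\cite{Athreya}. Kelmer~\cite{Kelmer2} and Kelmer--Yu~\cite{KY} obtained sharp results on homogeneous spaces for targets invariant under a maximal compact subgroup.

Small balls do not have this invariance. The usual bounds for matrix coefficients involve Sobolev norms, which blow up as the ball shrinks, and the resulting exponent is not sharp even on quotients of $SL(2,\R)$; see~\cite{Kelmer1}. On strata there is a second obstacle. Sharp exponents in spectral arguments of this kind typically require temperedness (see~\cite{GGN}), and the Laplacian along $SL(2,\R)$-orbits may have eigenvalues in $(0,1/4)$. As far as we know, not even the exponent in the hitting time of small balls was known for the horocycle flow on any stratum of genus at least two.

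In this paper we determine the exact threshold, for every center and for every ergodic invariant measure not carried by a closed orbit. Our results are of two kinds:

\begin{enumerate}
\item \emph{Shrinking targets.} We prove a zero--one law of Khintchine type (Theorem~\ref{khintchine}) and find the order of magnitude of hitting times (Theorem~\ref{hitting}).
\item \emph{Averages of concentrated functions.} We show that averages over balls in $SL(2,\R)$ flatten a function at essentially the tempered rate, whether or not there are small eigenvalues (Theorem~\ref{flatten}). This is deduced from a theorem of Avila and Gou\"ezel~\cite{AG}, and it removes the second obstacle.
\end{enumerate}

As in~\cite{AM2}, we use a variance estimate, and we study long pieces of unipotent orbits by renormalizing with the diagonal group. To avoid the loss from Sobolev norms, we integrate the correlations over time before estimating them. After renormalization, this integral is an average over a definite proportion of a ball in $SL(2,\R)$. The price is that the renormalized target may overlap itself. We control the overlap using the linear structure of period coordinates.

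\subsection{Organization} Our results are stated in \S\ref{results}. In \S\ref{averages} we prove the estimate for ball averages, and in \S\ref{returns} we bound the overlap. These are combined in \S\ref{correlations} to estimate correlations of small balls. The shrinking target theorems are deduced in \S\ref{bc}.

\section{Statement of results}\label{results}

\subsection{Affine measures}\label{setting}

Let $G=SL(2,\R)$ and $K=SO(2)$, and put
$$h_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad \hb_t=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad a_\lambda=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix}.$$
We write $\|g\|$ for the operator norm.

Let $\mu$ be an ergodic $G$-invariant probability measure on a stratum of unit area translation surfaces. By Eskin--Mirzakhani~\cite{EM}, $\mu$ is affine. This means that it lives on an orbifold $\M=\tM/\Gamma$, properly immersed in the stratum, with the following structure.

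\begin{itemize}
\item $\tM$ is a connected manifold of marked surfaces. The group $\Gamma$ consists of mapping classes, acts properly discontinuously, and commutes with $G$.
\item There is a subspace $V$ of real relative cohomology such that the period map $x\mapsto(x_1,x_2)\in V^2$ is a local diffeomorphism from $\tM$ to the hypersurface of area one. The classes $x_1,x_2$ are linearly independent. The group $G$ acts on the pair $(x_1,x_2)$ by matrix multiplication.
\item Each $\gamma\in\Gamma$ acts by $(x_1,x_2)\mapsto(Ax_1,Ax_2)$ for some $A\in GL(V)$ with $|\det A|=1$.
\item Up to a constant, the lift of $\mu$ assigns to a small set the Lebesgue measure of the cone over it in $V^2$.
\end{itemize}

Let $n=\dim V$, so that $D:=\dim\M=2n-1$. The case $n=2$ is that of a closed $G$-orbit. \emph{We assume throughout that $n\ge3$}, so $D\geq5$. This includes the Masur--Veech measure on every component of every stratum of genus at least two.

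We give $\tM$ the continuous Finsler metric of Avila--Gou\"ezel--Yoccoz~\cite{AGY},
$$\|v\|_x=\sup_{\sigma}\frac{|v(\sigma)|}{|x(\sigma)|},$$
where $\sigma$ runs over the saddle connections of $x$. Let $d$ denote the resulting $\Gamma$-invariant distance, and also the quotient distance on $\M$. Locally on $\tM$, it is bi-Lipschitz to the Euclidean distance between periods. Directly from the definition,
\begin{equation}\label{lip}
d(gx,gx')\le\|g\|^2d(x,x'),\qquad d(e^Xx,x)\le\|X\|\qquad(g\in G,\ X\in\mathfrak{sl}(2,\R)).
\end{equation}

\subsection{Shrinking targets}

Our main result is the following.

\begin{Theorem}\label{khintchine}
Let $y\in\M$, and let $\epsilon:[0,\infty)\to(0,\infty)$ be non-increasing. The set
$$\{x\in\M:\ d(h_tx,y)<\epsilon(t)\text{ for arbitrarily large }t\}$$
has measure $0$ if $\int_0^\infty\epsilon(t)^{D-1}\,dt<\infty$, and measure $1$ otherwise.
\end{Theorem}

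Let $B_r$ be the open ball of radius $r$ about $y$, and let
$$\tau_r(x)=\inf\{t\ge0:h_tx\in B_r\}.$$

\begin{Theorem}\label{hitting}
For every $y\in\M$ there are $C,c,r_0>0$ such that for all $r\le r_0$ and $T\ge1$,
$$\mu(\tau_r\le T)\le CTr^{D-1},\qquad \mu(\tau_r>T)\le \frac{C}{Tr^{D-1}}+\frac{C}{T^{c}}.$$
\end{Theorem}

Thus $r^{D-1}\tau_r$ is bounded away from $0$ and $\infty$ in probability as $r\to0$. We also obtain logarithm laws.

\begin{Cor}\label{loglaw}
For every $y\in\M$ and $\mu$-almost every $x$,
$$\lim_{r\to0}\frac{\log\tau_r(x)}{-\log r}=D-1,\qquad
\limsup_{t\to\infty}\frac{-(D-1)\log d(h_tx,y)-\log t}{\log\log t}=1.$$
\end{Cor}

\noindent\textbf{Remarks:}
\begin{itemize}
\item There is no Diophantine condition on $y$. It may be a Veech surface, or lie on a closed horocycle.
\item For the stratum $\mathcal H(2)$ we have $D=7$. A typical horocycle therefore needs time about $r^{-6}$ to come within $r$ of the regular octagon.
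\item The statements are unchanged if $d$ is replaced by a distance that is bi-Lipschitz to it near $y$. They also hold for balls in the stratum, which meet $\M$ in finitely many sheets.
\item The exceptional set of $x$ depends on $y$. We do not estimate the time after which an orbit has visited all small balls in a compact set.
\end{itemize}

\subsection{Averages of concentrated functions}

For a function $f$ on $\M$ and a finite measure $\nu$ on $G$, write $gf=f\circ g^{-1}$ and $\nu*f=\int gf\,d\nu(g)$. For $\lambda\ge2$, let $\beta_\lambda$ be the normalized Haar measure on $G_\lambda=\{g:\|g\|\le\lambda\}$.

\begin{Theorem}\label{flatten}
For every $\eta>0$ there is a $C_\eta$ such that for all $\lambda\ge2$ and $f\in L^2(\mu)$,
$$\|\beta_\lambda*f\|_2\le C_\eta\lambda^{\eta}\left(\lambda^{-1}\|f\|_2+\|f\|_1\right).$$
\end{Theorem}

If there were no eigenvalues in $(0,1/4)$, this would be the standard tempered bound. The point is that their contribution is absorbed by the $L^1$ norm.

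\section{Ball averages}\label{averages}

We write $X\lesssim Y$ if $X\le CY$, for numbers, functions or measures, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Constants may depend on $\M$, on $y$, on $\eta$, and on fixed cutoff functions. Haar measure on $G$ is denoted by $dg$ or $|\cdot|$, and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\mu)$.

\subsection{Spectral results}

Let $\Delta$ be the hyperbolic Laplacian along $G$-orbits, acting on the $K$-invariant functions in $L^2(\mu)$.

\begin{Theorem}[\cite{AG}, Main Theorem]\label{AGthm}
For every $\delta>0$, the spectrum of $\Delta$ in $[0,1/4-\delta]$ consists of finitely many eigenvalues, each of finite multiplicity.
\end{Theorem}

In particular there is a spectral gap. Let $\Theta$ be the generator of $K$, and put $\mathcal S(f)=\sum_{j\le3}\|\Theta^jf\|_2$. By Ratner's estimate~\cite{Ratner}, there is an $\alpha>0$ such that
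\begin{equation}\label{ratner}
\left|\langle a_\lambda f_1,f_2\rangle-\int f_1\,d\mu\int f_2\,d\mu\right|\lesssim\lambda^{-\alpha}\,\mathcal S(f_1)\,\mathcal S(f_2)\qquad(\lambda\ge1).
\end{equation}

\subsection{Convolutions}

The measures $\beta_\lambda$ are symmetric and bi-$K$-invariant, and $|G_\lambda|\asymp\lambda^2$. Put $\beta=\beta_4$.

\begin{lemma}\label{conv}
There is an absolute constant $C_0$ such that, whenever $\lambda_1,\dots,\lambda_m\ge1$ have product $\lambda\ge2$,
\begin{equation}\label{product}
\beta_\lambda\le C_0^m\,\beta_{4\lambda_1}*\cdots*\beta_{4\lambda_m}.
\end{equation}
Moreover, for $\lambda\ge1/2$,
\begin{equation}\label{arc}
\int_{-1}^1\beta*\delta_{a_\lambda h_u}\,du\lesssim\beta_{32\lambda},\qquad
\int_{-1}^1\beta*\delta_{a_\lambda^{-1}\hb_u}\,du\lesssim\beta_{32\lambda}.
\end{equation}
\end{lemma}

\noindent\textbf{Proof:} By the Cartan decomposition, any $g\in G_\lambda$ is a product $g_1\cdots g_m$ with $\|g_i\|\le\lambda_i$. For arbitrary $b_1,\dots,b_{m-1}\in G_2$ we also have
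$$g=(g_1b_1)(b_1^{-1}g_2b_2)\cdots(b_{m-1}^{-1}g_m).$$
So the convolution of the indicator functions of the sets $G_{4\lambda_i}$ is at least $|G_2|^{m-1}$ on $G_\lambda$. Normalizing gives (\ref{product}).

The first measure in (\ref{arc}) is supported in $G_{32\lambda}$. Its density at $g$ is a constant times the length of $\{u\in[-1,1]:g\in G_4a_\lambda h_u\}$. If $u$ and $u'$ lie in this set, then $h_{\lambda^2(u-u')}=a_\lambda h_{u-u'}a_\lambda^{-1}\in G_{16}$. The length is therefore $O(\lambda^{-2})$. The second measure is treated in the same way.\qed\medskip

\subsection{Proof of Theorem~\ref{flatten}}

We iterate an inequality of Doeblin--Fortet type. We may assume that $f\ge0$ and $\eta<1$.

Write points of the spectrum of $\Delta$ as $(1-s^2)/4$, with $s\in[0,1]\cup i\R$. Convolution with $\beta_\lambda$ annihilates the orthogonal complement of the $K$-invariant functions. On $K$-invariant functions it is the spectral multiplier $\int\varphi_s\,d\beta_\lambda$, where $\varphi_s$ is the spherical function. The standard bound
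$$|\varphi_s(g)|\lesssim\|g\|^{-1+\operatorname{Re}s}(1+\log\|g\|)$$
shows that this multiplier is $O(\lambda^{-1+\operatorname{Re}s}\log\lambda)$.

Let $P$ be the orthogonal projection onto the span of the eigenfunctions with real $s\ge\eta/4$. It has finite rank by Theorem~\ref{AGthm}. Choose $\lambda_0\geq2$ so large that $C_0\le\lambda_0^{\eta/2}$ and, with $\theta=\lambda_0^{-1+\eta/2}$,
$$\|\beta_{4\lambda_0}*(f-Pf)\|_2\le\tfrac{\theta}{2}\|f\|_2\qquad\text{for all }f.$$
Write $Pf=\sum_j\langle f,e_j\rangle e_j$, and split each $e_j$ into a bounded function and a function of small $L^2$ norm. This gives $\|Pf\|_2\le\frac\theta2\|f\|_2+C\|f\|_1$ for some $C$. Hence
$$\|\beta_{4\lambda_0}*f\|_2\le\theta\|f\|_2+C\|f\|_1.$$
Averaging does not increase the $L^1$ norm, so by induction
$$\|\beta_{4\lambda_0}^{*m}*f\|_2\le\theta^m\|f\|_2+\frac{C}{1-\theta}\|f\|_1.$$
Given $\lambda$, choose $m$ with $\lambda_0^{m-1}<\lambda\le\lambda_0^m$. By (\ref{product}),
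$$\beta_\lambda\lesssim\beta_{\lambda_0^m}\le\lambda_0^{m\eta/2}\beta_{4\lambda_0}^{*m},$$
and the theorem follows.\qed

\section{Returns to small balls}\label{returns}

Fix $y\in\M$ and a lift $\tilde y\in\tM$, and let $\tB_r$ be the ball of radius $r$ about $\tilde y$. From now on, all radii are assumed small enough in terms of $y$. Since $\mu$ has a smooth positive density, $\mu(B_r)\asymp r^D$.

\subsection{A single return}

\begin{lemma}\label{local}
There is a compact neighborhood $\Omega$ of the identity in $G$ with the following properties.
\begin{enumerate}
\item If $g\in\Omega$ and $gB_r\cap B_r\ne\emptyset$, then $\|g-I\|\lesssim r$.
\item If $\|g\|\le r^{-2/5}$, then $\mu\{z\in B_r:gz\in\Omega B_r\}\lesssim r^D/\|g\|$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof:} Choose $\delta_0$ so that the period map is bi-Lipschitz on $\tB_{3\delta_0}$, and so that $d(\gamma\tilde y,\tilde y)>5\delta_0$ for all $\gamma\in\Gamma$ not fixing $\tilde y$. By (\ref{lip}), we can choose $\Omega$ so that its elements move every point by less than $\delta_0$. For $r\le\delta_0$, any two $\Gamma$-translates of $\Omega\tB_r$ then either coincide or are at distance more than $\delta_0$.

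(1) There is a $z\in\tB_r$ such that $gz$ lies in a translate of $\tB_r$. By the choice of $\delta_0$, this translate is $\tB_r$ itself. So the periods of $gz$ and $z$ differ by $O(r)$. The periods $z_1,z_2$ range over a compact set of linearly independent pairs, and hence $\|g-I\|\lesssim r$.

(2) By (\ref{lip}), $g\tB_r$ has diameter at most $2r^{1/5}<\delta_0$. It therefore meets at most one translate of $\Omega\tB_r$. So it is enough to bound the measure of
$$Z=\{z\in\tB_r:\gamma gz\in\Omega\tB_r\}$$
for a single $\gamma\in\Gamma$. Let $A\in GL(V)$ be the action of $\gamma$. We may assume that there is a point $z^0\in Z$. Let $\Pi\subset V$ be the plane spanned by its periods. The periods of $\gamma gz^0$ span $A\Pi$.

Since $\det g=1$, the wedge product of the periods of $\gamma gz^0$ is $Az^0_1\wedge Az^0_2$. Both $z^0$ and $\gamma gz^0$ have periods in a fixed compact set of independent pairs. Hence $A$ distorts area on $\Pi$ by a bounded factor. As $|\det A|=1$, the induced map $V/\Pi\to V/A\Pi$ also distorts volume by a bounded factor. These quotients are non-zero because $n\ge3$, so the induced map has norm $\gtrsim1$. Thus there is a linear functional $\ell$ on $V$ with
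$$\|\ell\|=1,\qquad \ell|_{A\Pi}=0,\qquad \|\ell\circ A\|\gtrsim1.$$

The functional $\ell$ vanishes on the periods of $\gamma gz^0\in\Omega\tB_r$, and so on the periods of some point of $\tB_r$. It is therefore $O(r)$ on the periods of every point of $\tB_r$, and of every point of $\Omega\tB_r$. So the linear map
$$L:V^2\to\R^2,\qquad L(z_1,z_2)=g\begin{pmatrix}\ell(Az_1)\\ \ell(Az_2)\end{pmatrix}$$
is $O(r)$ on $Z$, while $\|L\|\gtrsim\|g\|$. It follows that
$$\{sz:z\in Z,\ 1-r\le s\le1\}\subset V^2$$
lies in a slab of width $O(r/\|g\|)$. It also lies in a ball of radius $O(r)$, so its Lebesgue measure is $O(r^{2n}/\|g\|)$. This Lebesgue measure is comparable to $r$ times the measure of $Z$, and $D=2n-1$.\qed\medskip

Let $F\subset G$ be a fixed compact set. Cover $F$ by finitely many sets $F'$ with $F'F'^{-1}\subset\Omega$, and apply part (1). We find that for every $x\in\M$,
\begin{equation}\label{time}
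|\{g\in F:gx\in B_r\}|\lesssim r^3,\qquad \operatorname{Leb}\{|t|\le1:h_tx\in B_r\}\lesssim r.
\end{equation}

Next cover $F$ by finitely many sets $\Omega^{-1}g_i$, and apply part (2) to the elements $g_ih_m$. For $|m|\le2r^{-1/3}$, the set of $z\in B_r$ such that $Fh_mz$ meets $B_r$ has measure $O(r^D/(1+|m|))$. Together with (\ref{time}), this gives
\begin{equation}\label{cell}
\int_{Fh_m}\langle g\one_{B_r},\one_{B_r}\rangle\,dg
=\int_{B_r}|\{g\in F:gh_mz\in B_r\}|\,d\mu(z)\lesssim\frac{r^{D+3}}{1+|m|}.
\end{equation}

\subsection{Overlap of the renormalized ball}

We now push $B_r$ by the geodesic flow and thicken it along $G$-orbits. If the result did not overlap itself, the right side of the next estimate would be $r^{D+3}$. What matters for us is that the exponent of $T$ is less than $1$.

\begin{Prop}\label{overlap}
For $1\le T\le1/r$,
$$\big\|\beta*\big(a_{\sqrt T}^{-1}\one_{B_r}\big)\big\|_2^2\lesssim r^{D+3}\,T^{3/4}.$$
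\end{Prop}

\noindent\textbf{Proof:} Fix a small absolute constant $\delta>0$. For $s>0$, let $\nu_s$ be the distribution of $h_ua_\lambda\hb_v$ when $(u,\lambda,v)$ is uniform in
$$[-\delta s,\delta s]\times[1-\delta,1+\delta]\times[-\delta/T,\delta/T].$$
Its density with respect to Haar measure is $O(T/s)$.

The conjugate $a_{\sqrt T}^{-1}\nu_Ta_{\sqrt T}$ does not depend on $T$, and its density is bounded below near the identity. So $\beta$ is dominated by a multiple of a finite sum of its left translates. Hence
$$\big\|\beta*\big(a_{\sqrt T}^{-1}\one_{B_r}\big)\big\|_2\lesssim\|\nu_T*\one_{B_r}\|_2.$$
Let $s=T/\lceil T^{2/3}\rceil$, so that $\frac12T^{1/3}\le s\le T^{1/3}$. Since $T/s$ is an integer, $\nu_T$ is an average of left translates of $\nu_s$. Writing $S$ for the support of $\nu_s$, we obtain
$$\|\nu_T*\one_{B_r}\|_2^2\le\|\nu_s*\one_{B_r}\|_2^2\lesssim\frac Ts\int_{S^{-1}S}\langle g\one_{B_r},\one_{B_r}\rangle\,dg.$$

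Because $s\le T$, the set $a_{\sqrt s}^{-1}S^{-1}Sa_{\sqrt s}$ lies within $O(\delta)$ of the identity. Its elements can thus be written as $\hb_va_\lambda h_u$ with $|u|,|v|\le1$ and $1/2\le\lambda\le2$. Conjugating back, we see that $S^{-1}S$ is covered by the sets $Fh_m$, for integers $|m|\le s+1$, with $F$ a fixed compact set. Since $s+1\le2r^{-1/3}$, (\ref{cell}) bounds the last display by a multiple of
$$\frac Ts\,r^{D+3}\log(2+s)\lesssim r^{D+3}T^{3/4}.\qed$$

\section{Correlations}\label{correlations}

Fix a smooth even function $\chi\ge0$, supported in $[-1,1]$, with integral $1$. Put
$$\phi_r=\int\chi(v)\,\hb_{rv}\one_{B_r}\,dv.$$
Then $0\le\phi_r\le1$ and $\int\phi_r\,d\mu=\mu(B_r)$. By (\ref{lip}), $\phi_r$ vanishes outside $B_{2r}$.

Let $E=D-9/8$. The essential point in the next proposition is that $E<D-1$: the correlations attain their asymptotic value well before the expected hitting time.

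\begin{Prop}\label{corr}
There is a $c\in(0,1)$ such that the following hold.
\begin{enumerate}
\item If $1\le T\le1/r$, then $\displaystyle\int_{T/2}^{2T}\langle h_t\phi_r,\phi_r\rangle\,dt\lesssim r^{D+1}T^{-1/4}$.
\item If $1/r\le T\le r^{-E}$, then $\displaystyle\int_{T/2}^{2T}\langle h_t\phi_r,\phi_r\rangle\,dt\lesssim r^{D+17/16}$.
\item Let $\omega$ be a Lipschitz function supported in $[1/2,2]$. If $T\ge\min(r_1,r_2)^{-E}$, then
$$\int\omega(t/T)\langle h_t\phi_{r_1},\phi_{r_2}\rangle\,dt=T\mu(B_{r_1})\mu(B_{r_2})\left(\int\omega+O(T^{-c})\right).$$
The implied constant depends on $\omega$ only through its Lipschitz constant.
\end{enumerate}
\end{Prop}

Since $\chi$ is even, we have
\begin{equation}\label{unfold}
\langle h_t\phi_{r_1},\phi_{r_2}\rangle=\iint\chi(v_1)\chi(v_2)\,\big\langle\hb_{r_2v_2}h_t\hb_{r_1v_1}\one_{B_{r_1}},\one_{B_{r_2}}\big\rangle\,dv_1\,dv_2.
\end{equation}
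We will compute Haar measure from the matrix entries $g_{ij}$. It is given by either of the expressions $dg_{11}\,dg_{12}\,dg_{22}/|g_{12}|$ and $dg_{11}\,dg_{12}\,dg_{21}/|g_{11}|$.

\subsection{Short times}

We prove part (1). The group element in (\ref{unfold}) is
$$g=\begin{pmatrix}1+trv_1&t\\ r(v_1+v_2)+tr^2v_1v_2&1+trv_2\end{pmatrix},$$
and $dg=r^2t\,dv_1\,dv_2\,dt$. As $rT\le1$, the conjugate $a_{\sqrt T}^{-1}ga_{\sqrt T}$ lies in $G_C$ for an absolute constant $C$. With $f=a_{\sqrt T}^{-1}\one_{B_r}$, it follows that
$$\int_{T/2}^{2T}\langle h_t\phi_r,\phi_r\rangle\,dt\lesssim\frac{\langle\beta_C*f,f\rangle}{r^2T}.$$
Two applications of (\ref{product}) give $\beta_C\lesssim\beta*\beta_{16C}*\beta$. Hence $\langle\beta_C*f,f\rangle\lesssim\|\beta*f\|_2^2$, and Proposition~\ref{overlap} completes the proof.\qed

\subsection{Renormalization}

Put
$$\psi_r=a_{\sqrt r}\one_{B_r},\qquad N_r=r^{-(D-9/4)/2}.$$
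Proposition~\ref{overlap} with $T=1/r$ says that $\|\beta*\psi_r\|_2\lesssim N_rr^D$. Also $\|\beta*\psi_r\|_1\asymp r^D$. Since $\beta_\lambda\lesssim\beta_{4\lambda}*\beta$, Theorem~\ref{flatten} gives
\begin{equation}\label{flat}
\|\beta_\lambda*\psi_r\|_2\lesssim\lambda^\eta\left(1+\frac{N_r}{\lambda}\right)r^D\qquad(\lambda\ge2).
\end{equation}

Now fix $r_1,r_2$, and abbreviate $\psi_i=\psi_{r_i}$ and $N_i=N_{r_i}$. We can factor any $\lambda\ge2$ as $\lambda_1\lambda_2$, either with $\lambda_i\ge N_i$ for both $i$, or with $1\le\lambda_i\le N_i$ for both $i$. By (\ref{product}), the Cauchy--Schwarz inequality and (\ref{flat}),
\begin{equation}\label{bilinear}
\langle\beta_\lambda*\psi_1,\psi_2\rangle\lesssim\lambda^\eta\left(1+\frac{N_1N_2}{\lambda}\right)(r_1r_2)^D.
\end{equation}

Let $r=\min(r_1,r_2)$, suppose that $rT\ge1$, and put $R=T\sqrt{r_1r_2}\geq1$. Let $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in K$. For $t>0$ we have
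$$h_t=\hb_{1/t}\,a_tw\,\hb_{1/t},\qquad w\hb_v=h_{-v}w,\qquad wa_\lambda^{-1}=a_\lambda w.$$
Hence, for $t=Ts$,
$$a_{\sqrt{r_2}}\big(\hb_{r_2v_2}h_t\hb_{r_1v_1}\big)a_{\sqrt{r_1}}^{-1}=\hb_v\,a_{Rs}\,h_u\,w,$$
where $v=v_2+1/(r_2t)$ and $u=-v_1-1/(r_1t)$. Define the non-negative function
$$\Phi(v,s,u)=\langle\hb_va_{Rs}h_uw\psi_1,\psi_2\rangle.$$
For any bounded $\omega$ supported in $[1/2,2]$, (\ref{unfold}) becomes
\begin{multline}\label{renorm}
\frac1T\int\omega(t/T)\langle h_t\phi_{r_1},\phi_{r_2}\rangle\,dt\\
=\iiint\omega(s)\,\chi\Big(v-\frac1{r_2Ts}\Big)\chi\Big(u+\frac1{r_1Ts}\Big)\Phi(v,s,u)\,dv\,ds\,du.
\end{multline}

Let $Q^+$ be the integral of $\Phi$ over the box $\{|u|,|v|\le3,\ 1/4\le s\le4\}$. This box contains the support of the integrand in (\ref{renorm}). On it, the element $\hb_va_{Rs}h_u$ has norm $O(R)$, and Haar measure is $R^2s\,dv\,ds\,du$. Thus $Q^+\lesssim\langle\beta_{CR}*\psi_1,\psi_2\rangle$, and (\ref{bilinear}) gives
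\begin{equation}\label{Qplus}
Q^+\lesssim R^\eta\left(1+\frac{N_1N_2}{R}\right)(r_1r_2)^D.
\end{equation}

\subsection{Intermediate times}

We prove part (2). Take $r_1=r_2=r$, so that $R=rT\le r^{-D}$, and let $\omega$ be the indicator function of $[1/2,2]$. By (\ref{renorm}) and (\ref{Qplus}),
$$\int_{T/2}^{2T}\langle h_t\phi_r,\phi_r\rangle\,dt\lesssim TQ^+\lesssim R^\eta\big(Tr^{2D}+r^{D+5/4}\big)\lesssim r^{-D\eta}\,r^{D+9/8}.$$
Now take $\eta=1/(16D)$.\qed

\subsection{Long times}

We prove part (3). The idea is to split $a_R$ into three factors. The outer two flatten the targets, and the middle one mixes them.

Put $M=R/(N_1N_2)$. The hypothesis $r\ge T^{-1/E}$ gives
\begin{equation}\label{room}
rT\ge T^{1/2},\qquad M\ge Tr^{D-5/4}\ge T^{1/(8D)},\qquad R\le T.
\end{equation}
In particular $Q^+\lesssim T^\eta(r_1r_2)^D$, by (\ref{Qplus}). As $\chi$ is Lipschitz, (\ref{renorm}) differs by $O(T^{-1/2}Q^+)$ from
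$$Q=\iiint\omega(s)\chi(v)\chi(u)\,\langle\hb_va_s\,a_R\,h_uw\psi_1,\psi_2\rangle\,dv\,ds\,du.$$

Let $\kappa=T^{-\alpha/(104D)}$, with $\alpha$ as in (\ref{ratner}). This is small, since the radii are small. Choose a smooth symmetric probability density $\rho$ on $G$, supported in $\{\|g-I\|\le\kappa\}$, whose derivatives of order at most $3$ are $O(\kappa^{-6})$.

For $g_1,g_2$ in the support of $\rho$, consider
$$p=a_{N_2}\,g_2\,a_M\,g_1\,a_{N_1}.$$
We have $\|p-a_R\|\le3\kappa R$. Reading off the first row and column, we get
$$p=\hb_{v'}a_{Rs'}h_{u'},\qquad |u'|,\ |v'|,\ |s'-1|\lesssim\kappa.$$
Consequently
$$\hb_va_s\,p\,h_u=\hb_{v+v'/s^2}\,a_{Rss'}\,h_{u+u'}.$$
The change of variables $(v,s,u)\mapsto(v+v'/s^2,\,ss',\,u+u')$ moves points by $O(\kappa)$ and has Jacobian $1+O(\kappa)$. The weight $\omega(s)\chi(v)\chi(u)$ is Lipschitz and $\Phi\ge0$. Therefore replacing $a_R$ by $p$ changes $Q$ by $O(\kappa Q^+)$.

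Averaging over $g_1$ and $g_2$ with respect to $\rho$, we obtain
\begin{equation}\label{inserted}
Q=\int\omega(s)\,\langle a_M\xi_1,\xi_2^s\rangle\,ds+O(\kappa Q^+),
\end{equation}
where
$$\xi_1=\rho*\int\chi(u)\,a_{N_1}h_uw\psi_1\,du,\qquad
\xi_2^s=\rho*\int\chi(v)\,a_{sN_2}^{-1}\hb_v\psi_2\,dv.$$
These functions have integrals $\mu(B_{r_1})$ and $\mu(B_{r_2})$.

Derivatives along $K$ fall on $\rho$, and the derivatives of $\rho$ of order at most $3$ are dominated by a multiple of $\kappa^{-6}\beta$. By (\ref{arc}), for $j\le3$ we have the pointwise bounds
$$|\Theta^j\xi_1|\lesssim\kappa^{-6}\,\beta_{32N_1}*\psi_1,\qquad|\Theta^j\xi_2^s|\lesssim\kappa^{-6}\,\beta_{32sN_2}*\psi_2.$$
Since $N_i\le T$, (\ref{flat}) gives
$$\mathcal S(\xi_1)\lesssim\kappa^{-6}T^\eta r_1^D,\qquad\mathcal S(\xi_2^s)\lesssim\kappa^{-6}T^\eta r_2^D.$$
By (\ref{room}) and the choice of $\kappa$, we have $M^{-\alpha}\kappa^{-12}\le\kappa$. So (\ref{ratner}) yields
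$$\langle a_M\xi_1,\xi_2^s\rangle=\mu(B_{r_1})\mu(B_{r_2})+O\big(\kappa T^{2\eta}(r_1r_2)^D\big).$$
Inserting this in (\ref{inserted}), we find that (\ref{renorm}) equals
$$\mu(B_{r_1})\mu(B_{r_2})\left(\int\omega+O\big(T^{2\eta}(\kappa+T^{-1/2})\big)\right).$$
Taking $\eta$ small enough completes the proof of Proposition~\ref{corr}.\qed

\section{Borel--Cantelli arguments}\label{bc}

Expectations and variances in this section are taken with respect to $\mu$. Fix a smooth function $\zeta\ge0$, supported in $[1,2]$, with integral $1$. Define
$$X_{r,T}(x)=\frac1r\int\zeta(t/T)\,\phi_r(h_tx)\,dt.$$
This is a smoothed count of visits to the target. If $X_{r,T}(x)>0$, then $h_tx\in B_{2r}$ for some $t\in[T,2T]$. By invariance of $\mu$,
$$\E X_{r,T}=T\mu(B_r)/r\asymp Tr^{D-1}.$$

\begin{lemma}\label{variance}
For $T\ge1$,
$$\Var X_{r,T}\lesssim Tr^{D-1}+T^{-c}\,(Tr^{D-1})^2.$$
\end{lemma}

\noindent\textbf{Proof:} Let $\theta(s)=\int\zeta(s+s')\zeta(s')\,ds'$. This function is smooth, even, non-negative, and supported in $[-1,1]$. We have
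$$\Var X_{r,T}=\frac{2T}{r^2}\int_0^\infty\theta(t/T)\big(\langle h_t\phi_r,\phi_r\rangle-\mu(B_r)^2\big)\,dt.$$
Choose a smooth $\omega_1\geq 0$, supported in $[1/2,2]$, with $\sum_{k\in\mathbb Z}\omega_1(t/2^k)=1$ for $t>0$. Use it to split the integral into dyadic pieces. Only those with $2^k\le2T$ occur.

In the pieces with $2^k\le r^{-E}$, we discard the negative term $-\mu(B_r)^2$. The pieces with $k<0$ together contribute $O(r^{D+1})$, by the second bound in (\ref{time}) applied to $B_{2r}$. By parts (1) and (2) of Proposition~\ref{corr}, those with $1\le2^k\le r^{-E}$ contribute at most a multiple of
$$r^{D+1}\sum_{k\ge0}2^{-k/4}+r^{D+17/16}\log(1/r)\lesssim r^{D+1}.$$

For the remaining pieces, we apply part (3) at time $2^k$ with $\omega(s)=\omega_1(s)\theta(2^ks/T)$. These weights are uniformly Lipschitz. The main terms cancel, and the errors add up to $O(T^{1-c}r^{2D})$.\qed\medskip

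\noindent\textbf{Proof of Theorem~\ref{hitting}:} Suppose that $h_tx\in B_r$ for some $t\in[m,m+1]$. By (\ref{lip}), the orbit then spends time at least $r$ in $B_{2r}$ during $[m-1,m+2]$. The expected time it spends there is $3\mu(B_{2r})$. Markov's inequality gives
\begin{equation}\label{easy}
\mu\{x:h_tx\in B_r\text{ for some }t\in[m,m+1]\}\lesssim r^{D-1}.
\end{equation}
Summing over integers $0\le m\le T$ proves the first bound.

For the second bound we may assume that $T\ge2$. If $\tau_r(x)>T$, then $X_{r/2,T/2}(x)=0$. Chebyshev's inequality and Lemma~\ref{variance} now give the result.\qed\medskip

\noindent\textbf{Proof of Theorem~\ref{khintchine}:} If the integral converges, so does $\sum_m\epsilon(m)^{D-1}$. The result then follows from (\ref{easy}) and the Borel--Cantelli lemma.

Suppose that the integral diverges. Put
$$T_j=4^j,\qquad r_j=\min\big(\tfrac12\epsilon(2T_j),\,T_j^{-1/(D-1)}\big),\qquad p_j=T_jr_j^{D-1}\le1.$$
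Since $\epsilon$ is non-increasing, $\sum p_j=\infty$. Let $J$ be the set of sufficiently large $j$ with $p_j\ge j^{-2}$, so that still $\sum_{j\in J}p_j=\infty$. Because $E<D-1$, we have
\begin{equation}\label{late}
r_j^{-E}\le(j^2T_j)^{E/(D-1)}\le T_j\qquad(j\in J).
\end{equation}

Let $X_j=X_{r_j,T_j}$. Then $\E X_j\asymp p_j$, and $\Var X_j\lesssim p_j$ by Lemma~\ref{variance}. For $i<j$ in $J$,
$$\E(X_iX_j)=\frac1{r_ir_j}\int\zeta(t'/T_i)\int\zeta\Big(\frac{t+t'}{T_j}\Big)\langle h_t\phi_{r_i},\phi_{r_j}\rangle\,dt\,dt'.$$
Here $0\le t'\le2T_i\le T_j/2$. So the weight $\omega(s)=\zeta(s+t'/T_j)$ is supported in $[1/2,2]$ and has integral $1$. By (\ref{late}), $T_j\ge\min(r_i,r_j)^{-E}$. Part (3) of Proposition~\ref{corr} therefore applies to the inner integral, and gives
$$\E(X_iX_j)=\E X_i\,\E X_j\,\big(1+O(T_j^{-c})\big).$$
Thus the sum of all the covariances is at most a multiple of $\sum_jjT_j^{-c}<\infty$.

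It follows that the partial sums $\Sigma_N=\sum_{j\in J,\,j\le N}X_j$ satisfy
$$\E\Sigma_N\to\infty,\qquad\Var\Sigma_N\lesssim\E\Sigma_N+1.$$
By Chebyshev's inequality, $\mu(\Sigma_N<\frac12\E\Sigma_N)\to0$. As $\Sigma_N$ is non-decreasing in $N$, it tends to infinity almost everywhere. So for almost every $x$ there are infinitely many $j$ with $X_j(x)>0$. For each of these there is a $t\in[T_j,2T_j]$ with
$$d(h_tx,y)<2r_j\le\epsilon(2T_j)\le\epsilon(t).\qed$$

\medskip

\noindent\textbf{Proof of Corollary~\ref{loglaw}:} Apply Theorem~\ref{hitting} with $r=2^{-k}$ and $T=k^{\pm2}r^{-(D-1)}$. By the Borel--Cantelli lemma, for almost every $x$ and all large $k$,
$$k^{-2}2^{k(D-1)}<\tau_{2^{-k}}(x)\le k^22^{k(D-1)}.$$
Since $\tau_r$ is monotone in $r$, the first formula follows. For the second, apply Theorem~\ref{khintchine} to functions equal to $(t\log^bt)^{-1/(D-1)}$ for large $t$, with $b=1$ and with rational $b>1$.\qed

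\end{document}
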